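\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Open Problem}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\hP}{\widehat{\mathbb P}}
\newcommand{\hE}{\widehat{\mathbb E}}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ind}{\mathbf 1}
\newcommand{\erdos}{Erd\H{o}s--R\'enyi }
\newcommand{\pf}[1]{\medskip\noindent{\bf #1:} }

\begin{document}

\title[Percolation below six dimensions is not mean-field]{Percolation below six dimensions is not mean-field: the lattice and the discrete torus}
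\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider bond percolation on (a) $\bZ^d$ and (b) the $d$-dimensional discrete torus, either nearest neighbor or driven by a kernel $J(x)\asymp\|x\|^{-\alpha}$ with $\alpha>4d/3$. We prove the following for $d\le5$.
(i) On $\bZ^d$, whenever the critical point $\beta_c$ is finite, the susceptibility is not $O((\beta_c-\beta)^{-1})$, the critical volume tail is not $O(m^{-1/2})$, and the triangle diagram diverges. In particular, the upper critical dimension of nearest neighbor percolation is at least six. For $d=3,4,5$, earlier arguments to this effect needed a further assumption on the correlation length or the two-point function.
(ii) On the torus, no choice of critical point gives the susceptibility its \erdos behavior.
The main step holds in every dimension: for finite-range kernels, the mean-field bound on the susceptibility by itself forces clusters to spread at most diffusively along a sequence of scales.
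\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

We ask in which dimensions critical percolation can behave as it does on the complete graph, and we show that short-range models cannot do so when $d\le5$. We begin by recalling what this behavior is.

Inside its critical window, the \erdos random graph on $V$ vertices has maximal components of size $V^{2/3}$. Their sizes and their intrinsic geometry have scaling limits \cite{aldous,abg}, and these limits define the \erdos universality class. Below the window, the expected cluster size is of the order of the reciprocal of the distance to the critical point. On an infinite lattice, the corresponding statements are the \emph{mean-field bounds}
\begin{equation}\label{eq:intro}
\chi(\beta)\le \frac{C}{\beta_c-\beta}\qquad\text{and}\qquad \pr(|K|\ge m)\le \frac{C}{\sqrt m},
\end{equation}
where $\chi$ is the susceptibility and $K$ is the critical cluster of the origin. The two bounds are equivalent \cite{hut-ineq,hut-tri}, and the matching lower bounds always hold \cite{an,ab}. Both follow from the triangle condition \cite{an,ba}.

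Much is known in high dimensions. The triangle condition holds for nearest neighbor percolation when $d\ge11$ and for spread-out percolation when $d>6$ \cite{hs,fh}. In high dimensions, the cluster sizes on the torus have the \erdos scaling limit \cite{bchss,brn}, and large clusters on $\bZ^d$ have a super-Brownian limit \cite{brh}. Chatterjee, Maniyar, and Sen \cite{cms} established the \erdos metric scaling limit for long-range percolation on the torus and the hierarchical lattice with kernel $J(x)\asymp\|x\|^{-\alpha}$, $\alpha<5d/6$. They suggest that on the torus this behavior extends to $\alpha\le4d/3$ when $d\le6$, and to every $\alpha$ when $d\ge7$.

Much less is known in the other direction. The bounds \eqref{eq:intro} fail in the plane \cite{kz}, for long-range models with $\min\{\alpha-d,1\}>d/3$ \cite{bb}, and on the hierarchical lattice of low effective dimension \cite{hut-hier}; see \cite{hut-lr} for a detailed theory of the effectively long-range regime. These proofs use planarity or long edges. For short-range models with $d=3,4,5$, the hyperscaling inequalities of Chayes and Chayes \cite{cc} and Tasaki \cite{tasaki} show that \eqref{eq:intro} is incompatible with mean-field \emph{spatial} behavior, such as a correlation length of order $(\beta_c-\beta)^{-1/2}$. This leaves open the possibility that cluster volumes are mean-field while the clusters spread faster than diffusively. We are not aware of a previous proof that the triangle condition fails on $\bZ^3$. (For the Ising model, the divergence of the bubble diagram in $d=3,4$ was proved in \cite{dcp} by a reflection argument.)

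In this paper we exclude that possibility. We show that \eqref{eq:intro} alone implies an essentially diffusive upper bound on the spread of a cluster, and this contradicts hyperscaling when $d\le5$. The argument is not perturbative. It covers long-range kernels as well, and shows that for $d\le5$ the range of $\alpha$ proposed in \cite{cms} cannot be enlarged, at the level of the susceptibility.

Here is the idea. By Russo's formula, a long connection consists of two shorter ones glued at a pivotal edge. If the two were independent, their second moments would add and the spread would be diffusive. They repel each other, however, and \eqref{eq:intro} supplies no small parameter. We prove that under \eqref{eq:intro} the repulsion is local at most scales and is blind to the macroscopic displacement. For this we show that almost any cluster of volume $n^2$ can be attached to a typical larger cluster at a cost of at most $\log n\log\log n$. If clusters with atypical statistics were common at most scales $n=2^j$, these attachments would make a bounded submartingale oscillate infinitely often, because $\sum_j(j\log j)^{-1}=\infty$.

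The attachment estimate builds on the last-exit inequality used by Hutchcroft \cite{hut-tri}. We use it in the spirit of the indistinguishability theorem of Lyons and Schramm \cite{ls} and of interface arguments for Ising chains \cite{dyson}. That the gluing rate of two large clusters should factorize is the central point of \cite{brn}, where it is proved in high dimensions by other means.

\subsection{Organization of the paper}
Section~\ref{sec:results} contains the models, the results, and some open problems. Section~\ref{sec:prelim} sets up notation and collects a priori consequences of \eqref{eq:intro}. The proofs for $\bZ^d$ and for the torus are in Sections~\ref{sec:lattice} and~\ref{sec:torus} respectively.

\section{Model description, main results, and related open problems}\label{sec:results}

\subsection{Main results: the lattice}
Let $J:\bZ^d\to[0,\infty)$ be symmetric and summable, with $J(0)=0$ and with support generating $\bZ^d$. Join each pair $u\ne v$ independently with probability $1-e^{-\beta J(u-v)}$. Let $K_\beta$ be the cluster of the origin and put $\chi(\beta)=\E|K_\beta|$. The critical point $\beta_c$ satisfies $\chi(\beta)<\infty$ if and only if $\beta<\beta_c$ \cite{ab,an}. We assume $\beta_c<\infty$, which is automatic for $d\ge2$. Write
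\[
\eps=\beta_c-\beta,\qquad K=K_{\beta_c},\qquad \tau(x)=\pr(x\in K).
\]
With $|\cdot|$ the Euclidean norm, we consider, for $s\in(0,2]$, the tail condition
\begin{equation}\label{eq:tail}
\sum_{|v|>R}J(v)\le CR^{-s}\quad\text{for all }R\ge1 .
\end{equation}
Finite-range kernels satisfy it with $s=2$. If $J(x)\asymp\|x\|^{-\alpha}$, it holds with $s=\min\{\alpha-d,2\}$.

\begin{thm}[Failure of mean-field behavior]\label{thm:main}
Suppose \eqref{eq:tail} holds for some $s\in(d/3,2]$. Then
\begin{enumerate}
\item[(a)] $\limsup_{\beta\uparrow\beta_c}(\beta_c-\beta)\chi(\beta)=\infty$;
\item[(b)] $\limsup_{m\to\infty}\sqrt m\,\pr(|K|\ge m)=\infty$;
\item[(c)] $\sum_{x,y}\tau(x)\tau(y-x)\tau(y)=\infty$.
\end{enumerate}
In particular, these hold for nearest neighbor bond percolation on $\bZ^3$, $\bZ^4$, and $\bZ^5$, and for $J(x)\asymp\|x\|^{-\alpha}$ when $d\le5$, $\alpha>4d/3$, and $\beta_c<\infty$.
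\end{thm}

We deduce this from the next result, which holds in every dimension. Its hypothesis is the bound
\begin{equation}\label{eq:MF}\tag{MF}
\chi(\beta)\le C_0/(\beta_c-\beta)\quad\text{for all }\beta<\beta_c .
\end{equation}

\begin{thm}[Mean-field volumes bound the spread]\label{thm:spread}
Suppose \eqref{eq:MF} holds, and \eqref{eq:tail} holds for some $s\in(0,2]$. Then
\[
\limsup_{R\to\infty}\frac{\log\sum_{|x|\le R}\tau(x)}{\log R}\ge s .
\]
\end{thm}

\begin{rem}
Theorem~\ref{thm:main} rules out \eqref{eq:intro}, but gives no rate of divergence. It does not show that the critical exponents differ from their mean-field values, and it does not cover $d=6$.
\end{rem}

\begin{conj}
For nearest neighbor percolation, show that $\chi(\beta)\ge\eps^{-1-c}$ near $\beta_c$ for some $c>0$ when $3\le d\le5$, and that \eqref{eq:MF} fails when $d=6$.
\end{conj}

\subsection{Main results: discrete torus}
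Let $\bT_n^d=\bZ^d/n\bZ^d$, with the distance $\|\cdot\|$ inherited from $\ell^\infty$. We consider nearest neighbor percolation, and, as in \cite{cms}, the kernel $\rho(\|x-y\|)$ with $\rho(r)\asymp r^{-\alpha}$. Let $\chi_n(\beta)$ be the expected size of the cluster of a vertex.

\begin{thm}[No \erdos susceptibility on the torus]\label{thm:torus}
Let $d\le5$, and consider either nearest neighbor percolation or long-range percolation with $\alpha>4d/3$. There are no constants $0<c<C$ and sequence $\beta_n\ge n^{-d/3}$ such that, for all large $n$,
\begin{equation}\label{eq:ER}
\frac{c}{\beta_n-\beta}\le\chi_n(\beta)\le\frac{C}{\beta_n-\beta}\qquad\text{for }0\le\beta\le\beta_n-n^{-d/3}.
\end{equation}
\end{thm}

The estimate \eqref{eq:ER} holds on the complete graph with $n^d$ vertices and on high-dimensional tori \cite{bchss}. Control of the susceptibility below the window is also the starting point of the proofs of the \erdos limit in \cite{brn,cms}.

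\begin{conj}
In the setting of Theorem~\ref{thm:torus}, show that the maximal components do not converge to the limit of \cite{abg} under any normalization.
\end{conj}

\noindent{\bf Convention about constants:}
In Sections~\ref{sec:prelim} and~\ref{sec:lattice} we assume \eqref{eq:MF} throughout. We write $f\lesssim g$ if $f\le Cg$ with $C$ depending only on $J$ and $C_0$. Any further dependence is indicated.

\section{Notation and a priori estimates}\label{sec:prelim}

\subsection{Graph theoretic functionals and the size-biased law}\label{sec:notation}
Rescaling $\beta$, we assume $\sum_vJ(v)=1$. Then $\chi(\beta)\ge1/\eps$ and $\E|K_\beta|^2\le\chi(\beta)^3$ \cite{an}. We couple all values of $\beta$ by giving each pair $\{u,v\}$ a family of edges whose \emph{labels} form a Poisson process of rate $J(u-v)$ on $(0,\infty)$. The edges with label at most $\beta$ form a multigraph $\omega_\beta$. Expectations of sums over edges are computed by Mecke's formula, that is, by inserting the edge into an unconditioned configuration.

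Clusters are viewed as graphs, and $|G|$ is the number of vertices of $G$. The cluster of $v$ \emph{off} $S$, written $K^S_\beta(v)$, is its cluster after the vertices of $S$ are deleted. It is empty if $v\in S$. We omit the subscript when $\beta=\beta_c$. Distances, diameters, and depths are intrinsic unless stated otherwise.

The ball $B_G(u,r)$ consists of the vertices within distance $r$ of $u$ and the edges having an endpoint within distance $r-1$, with multiplicities ignored. An \emph{$r$-pattern} is a possible finite value $P$ of $B_G(0,r)$. We write
\[
N_P(G)=\#\{u\in G:\ B_G(u,r)=u+P\}.
\]

For $\beta<\beta_c$, the \emph{size-biased law} of the configuration and a marked vertex $X$ is
\[
\hE_\beta[F(\omega,X)]=\chi(\beta)^{-1}\sum_x\E\big[F(\omega,x);\ x\in K_\beta\big].
\]
By translation invariance, when the configuration is viewed from $X$, the origin is a uniform point of the cluster. This gives the following \emph{re-rooting property}. Partition $K_\beta$ by a translation-equivariant rule that depends on the labels and on $X$. Given the configuration and the part containing the origin, both viewed from $X$, the origin is uniform in that part.

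A \emph{scale} is a power of two $n\ge16$. A set of scales is \emph{thin} if
\[
\sum_{n\text{ in the set}}\frac1{\log n\,\log\log n}<\infty .
\]
Finite unions of thin sets are thin. For a thin set, the set of exponents $j=\log_2n$ has lower density zero. Indeed, otherwise there is $\Theta>1$ such that the exponents in $(\Theta^i,\Theta^{i+1}]$ contribute at least $c/i$ to the sum for all large $i$.

\subsection{Consequences of the mean-field bound}

\begin{lem}\label{lem:apriori}
The following hold. Parts (a)--(c) also hold for $\beta\le\beta_c$ and on any subgraph.
\begin{enumerate}
\item[(a)] $\pr(|K|\ge m)\lesssim m^{-1/2}$.
\item[(b)] $\E|B_K(0,r)|\lesssim r$.
\item[(c)] $\pr(K\text{ has a vertex at distance $r$ from }0)\lesssim 1/r$.
\item[(d)] $\pr(x\in K\text{ and $x$ is at distance at least $r$ from }0)\lesssim r^{-2}$ for every $x$.
\item[(e)] $\sum_{x\in F}\tau(x)\lesssim|F|^{1/3}$ for every finite $F\subset\bZ^d$.
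\end{enumerate}
\end{lem}

\pf{Proof}
By \cite{hut-tri}, $\pr(|K|\ge m)\le(2/m+4\eps^2/\beta)\chi(\beta)$ for $0<\beta<\beta_c$. Taking $\eps=m^{-1/2}$ gives (a). In particular, critical clusters are finite. A path of length at most $r$ in $\omega_{\beta_c}$ is present in $\omega_\beta$ with conditional probability at least $(\beta/\beta_c)^r$. Taking $\beta=\beta_cr/(r+1)$ gives (b). Both quantities are monotone in the graph and in $\beta$.

For (c) we follow Kozma and Nachmias \cite{kn}. Let $\Gamma(r)$ be the supremum of the probability in (c) over subgraphs and $\beta\le\beta_c$. If a cluster with at most $m$ vertices reaches distance $3r$, then some sphere with radius in $[r,2r]$ is nonempty and has at most $m/r$ vertices. Stopping a breadth-first search at the first such sphere gives
\[
\Gamma(3r)\le(m/r)\Gamma(r)^2+Cm^{-1/2}.
\]
Take $m=r^2/(6A)$ with $A$ large. Then $\Gamma(r)\le A/r$ implies $\Gamma(3r)\le A/(3r)$, which proves (c).

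For (d), explore the ball of radius $\lfloor r/2\rfloor-1$ around $0$, then the ball of the same radius around $x$ in the remaining graph, and apply (c) twice. Finally, (b) and (d) give $\sum_{x\in F}\tau(x)\lesssim r+|F|/r^2$, and we take $r=\lceil|F|^{1/3}\rceil$.
\qed

\medskip
Part (e) is a hyperscaling inequality of the type found in \cite{cc,tasaki,hut-power}.

\subsection{Clusters at scale $n$}
For $\Lambda\ge2$, let $\cK_n(\Lambda)$ be the set of connected graphs $G$ with $n^2/\Lambda\le|G|\le\Lambda n^2$ and diameter at most $\Lambda^2n$.

\begin{lem}\label{lem:regular}
Let $n$ be large and $n\le1/\eps\le2n$.
\begin{enumerate}
\item[(a)] $\E[|K_\beta|;\,K_\beta\notin\cK_n(\Lambda)]+\E[|K_\beta|;\,K\notin\cK_n(\Lambda)]\lesssim\Lambda^{-1/4}n$.
\item[(b)] If $\cE\subset\cK_n(\Lambda)$, then $\big(n\,\pr(K_\beta\in\cE)\big)^2\le C(\Lambda)\,n\,\pr(K\in\cE)$.
\end{enumerate}
\end{lem}

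\pf{Proof}
By Lemma~\ref{lem:apriori}(a), the event $|K_\beta|<n^2/\Lambda$ contributes $O(\Lambda^{-1/2}n)$ in (a). Since $\E|K_\beta|^2\lesssim n^3$, the event $|K_\beta|>\Lambda^{1/4}n^2$ contributes $O(\Lambda^{-1/4}n)$. The probability that $K_\beta$ or $K$ has too large a volume or diameter is $O(\Lambda^{-1/2}/n)$, and (a) follows.

For (b), put $\beta'=\beta^2/\beta_c$. Let $G\ni0$ be a finite connected multigraph, and let $w\le|G|$ be the total $J$-weight of the pairs touching it. Comparing Poisson probabilities,
\[
\pr(K_\beta=G)^2=e^{\eps^2w/\beta_c}\,\pr(K=G)\,\pr(K_{\beta'}=G).
\]
Now apply the Cauchy--Schwarz inequality, and use Lemma~\ref{lem:apriori}(a) at $\beta'$.
\qed

\medskip
Define the potential of a finite set $G$ by $U_G(u)=\sum_{z\in G}\tau(u-z)$.

\begin{lem}\label{lem:potential}
There is $C_1$ such that, with $\lambda_n=C_1\log n\log\log n$, for every fixed $\Lambda$,
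\[
\E\Big[\frac1{|K|}\sum_{u\in K}U_K(u)\ind\{U_K(u)>\lambda_n\};\ K\in\cK_n(\Lambda)\Big]=o(1/n).
\]
\end{lem}

\pf{Proof}
We use the Lorentz norms $\|h\|_{p,1}=\sum_{i\ge1}i^{1/p-1}h^*(i)$, where $h^*$ is the decreasing rearrangement of $h$. Lemma~\ref{lem:apriori}(e) gives $\tau^*(i)\lesssim i^{-2/3}$. The Young and H\"older inequalities in Lorentz spaces \cite{oneil} therefore give
\begin{equation}\label{eq:lorentz}
\|\tau*h\|_{3,1}\lesssim\|h\|_{3/2,1},\qquad\|gh\|_{3/2,1}\lesssim\|g\|_{3,1}\|h\|_{3,1},\qquad\|\tau*h\|_\infty\lesssim\|h\|_{3,1}.
\end{equation}
Let $f=\tau\ind\{\tau>n^{-2}\}$ and $Z=\sum_{z\in K}f(z)$. Then $\|f\|_{3/2,1}\lesssim\log n$, and $U_K(0)\le Z+\Lambda$ on $\{K\in\cK_n(\Lambda)\}$. We claim that
\begin{equation}\label{eq:moments}
\E\big[Z^k|B_K(0,r)|\big]\lesssim r\,k!\,(C\log n)^k\qquad\text{for all }k\ge0,\ r\ge1 .
\end{equation}
Suppose $y\in B_K(0,r)$ and $z_1,\dots,z_k\in K$. Attach the $z_i$ one at a time to a geodesic from $0$ to $y$. As in the tree-graph inequality \cite{an}, the BK inequality bounds the probability of this event by a sum over $(2k-1)!!\le2^kk!$ binary trees. Each tree edge carries a factor $\tau$, and the edge at $y$ is a connection of length at most $r$. Summing over $y$ gives $O(r)$.

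Fix a tree. A subtree with $j$ leaves $z_i$, hanging at a point $w$ of the path from $0$ to $y$, contributes a factor $g(w)$. Here $g=\tau*f$ if $j=1$, and $g=\tau*(g_1g_2)$ otherwise, with $g_1,g_2$ the factors of its two branches. By \eqref{eq:lorentz}, $\|g\|_{3,1}\le C^{2j-1}(C\log n)^j$. Now sum over the points $w$, starting with the one nearest to $y$, using the last inequality in \eqref{eq:lorentz}. This proves \eqref{eq:moments}.

Taking $r=\Lambda^2n$ in \eqref{eq:moments} gives $\E[e^{cZ/\log n};\,K\in\cK_n(\Lambda)]\lesssim\Lambda^3/n$ for some $c>0$. With $C_1=3/c$, it follows that
\[
\E\big[U_K(0)\ind\{U_K(0)>\lambda_n\};\ K\in\cK_n(\Lambda)\big]\le C(\Lambda)\,n^{-1}(\log n)^{-1/2}.
\]
By translation invariance, the left side is the expectation in the statement.
\qed

\subsection{The escape function}\label{sec:escape}
For finite $S$ and $\beta<\beta_c$, let $H_\beta(S,v)=\E|K_\beta^S(v)|/\chi(\beta)\in[0,1]$. Exploring the ball first shows that
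\[
\hP_\beta\big(B_{K_\beta}(0,r)=P\big)\le|P|\,\pr\big(B_{K_\beta}(0,r)=P\big).
\]
Since $B_{K_\beta}(0,r)\subset B_K(0,r)$ and $\E|B_K(0,r)|<\infty$, these laws are tight on the countable set of $r$-patterns. We may therefore fix a sequence $\beta_*\uparrow\beta_c$ along which
\[
H_{\beta_*}(S,v)\to H(S,v)\qquad\text{and}\qquad\hP_{\beta_*}\big(B_{K_{\beta_*}}(0,r)=P\big)\to\nu_P
\]
for all $S,v,r,P$. For each $r$, the $\nu_P$ sum to one. This is the construction of the incipient infinite cluster in \cite{hj}, taken along a subsequence. We write $\hP_*$ and $K_*$ for $\hP_{\beta_*}$ and $K_{\beta_*}$, and limits involving them are along this sequence.

Define
\[
b_S(u)=\sum_vJ(v-u)H(S,v),\qquad W(S)=\sum_{u\in S}b_S(u).
\]
Thus $b_S(u)\in[0,1]$ measures how easily a long arm attached at $u$ avoids $S$. It is non-increasing in $S$. The BK inequality gives
\begin{equation}\label{eq:block}
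b_{S\cup S'}(u)\ge b_S(u)-(J*\tau*\ind_{S'})(u).
\end{equation}
Finally, let
\[
\fa_r=\sum_{r\text{-patterns }P}\nu_P\,b_P(0),\qquad\fa=\inf_r\fa_r .
\]
The constant $\fa$ is the probability that two long arms glued at an edge avoid each other at every bounded distance from that edge.

\section{Proofs: the lattice}\label{sec:lattice}
The key result is that, at all but a thin set of scales, large critical clusters have the statistics given by $\nu$ and $\fa$.

\begin{prop}\label{prop:typical}
Let $(\Phi,\theta)$ be $(W,\fa)$, or $(N_P,\nu_P)$ for an $r$-pattern $P$. For all $\delta>0$ and $\Lambda\ge2$, the set of scales $n$ such that
\[
\pr\big(K\in\cK_n(\Lambda),\ \Phi(K)\le(\theta-4\delta)|K|\big)\ge2\delta/n
\]
is thin.
\end{prop}

We prove this in Sections~\ref{sec:reference}--\ref{sec:gluing}, where $\Phi,\theta,\delta,\Lambda$ are fixed. Sections~\ref{sec:indep} and~\ref{sec:susc} derive two consequences, and Section~\ref{sec:flow} completes the proofs of Theorems~\ref{thm:spread} and~\ref{thm:main}.

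\subsection{Existence of typical clusters}\label{sec:reference}

\begin{lem}\label{lem:reference}
There are $\Lambda_0\ge2$ and $\eta,t>0$ such that, for all large $m$,
\[
\pr\big(K\in\cK_m(\Lambda_0),\ W(K)\ge\eta|K|,\ \Phi(K)\ge(\theta-\delta)|K|\big)\ge t/m .
\]
\end{lem}

\pf{Proof}
Let $\beta=\beta_c-1/m$ and $S=K_\beta$. Every vertex of $K_*\setminus S$ is joined off $S$ to the outer endpoint of an edge that leaves $S$ and has label in $(\beta,\beta_*]$. Hence
\[
\E\big[|K_*|\,\big|\,S\big]\le|S|+\eps\chi(\beta_*)\sum_{u\in S}\sum_vJ(v-u)H_{\beta_*}(S,v).
\]
By dominated convergence, for any set $\cE$ of graphs,
\begin{equation}\label{eq:dom}
\limsup\hP_*(S\in\cE)\le\eps\,\E[W(K_\beta);K_\beta\in\cE]\le\eps\,\E[|K_\beta|;K_\beta\in\cE].
\end{equation}

By re-rooting, $\hE_*[\Phi(S)/|S|]$ equals $\hE_*[b_S(0)]$ if $\Phi=W$, and equals $\hP_*(B_S(0,r)=P)$ if $\Phi=N_P$. In the first case, $S\subset B_{K_*}(0,k)$ whenever $|S|\le k$. The lower limit is then at least $\fa_k-\eps\E[|K_\beta|;|K_\beta|>k]$ for every $k$, and hence at least $\fa$. In the second case, each edge of $B_{K_*}(0,r)$ lies in $\omega_\beta$ with conditional probability at least $\beta/\beta_c$. The lower limit is then at least $\nu_P-\delta/2$ for large $m$. In both cases,
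\[
\liminf\hP_*\big(\Phi(S)\ge(\theta-\delta)|S|\big)\ge\delta/2 .
\]
By \eqref{eq:dom}, \eqref{eq:MF}, and Lemma~\ref{lem:regular}(a), we can choose $\eta$ and $\Lambda_0$ independently of $m$ so that each of the events $W(S)<\eta|S|$ and $S\notin\cK_m(\Lambda_0)$ has upper limiting probability at most $\delta/8$. Let $\cE$ be the set of graphs in the statement. Then \eqref{eq:dom} gives $\pr(K_\beta\in\cE)\ge\delta/(4\Lambda_0m)$, and Lemma~\ref{lem:regular}(b) completes the proof.
\qed

\subsection{A bound on oscillations}\label{sec:osc}
Under $\hP_*$, call an edge of $K_*$ \emph{separating} if its removal separates $0$ from $X$. For such an edge $e$, let $D(e)$ be the side containing $0$. For $A\subset K_*$, define
\[
Y(A)=\frac{W(A)}{|A|}\ \text{ if }\Phi=W,\qquad Y(A)=\frac{\#\{u\in A:B_{K_*}(u,r)=u+P\}}{|A|}\ \text{ if }\Phi=N_P .
\]
Given $0<c_1<c_2$, let $\cO_n$ be the event that there are separating edges $e,e'$ with
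\[
c_1n^2\le|D(e)|<|D(e')|\le c_2n^2\qquad\text{and}\qquad Y(D(e'))\ge Y(D(e))+\delta .
\]

\begin{lem}\label{lem:osc}
We have $\sum_{\text{scales }n}\hP_*(\cO_n)\le C(c_1,c_2,\delta)$, uniformly in $\beta_*$.
\end{lem}

\pf{Proof}
For each bridge of $K_*$, consider the side that does not contain $X$. Any two of these sets are nested or disjoint. For $v\ge1$, partition $K_*$ into the maximal such sets of size at most $v$, together with singletons. Let $A_v$ be the part containing $0$. The partitions become finer as $v$ decreases, and $A_{|D(e)|}=D(e)$ for each separating $e$.

Let time run in the direction of decreasing $v$, and use the filtration generated by the configuration and the sets $A_v$, viewed from $X$. By re-rooting, $Y(A_v)$ is a martingale if $\Phi=N_P$. It is a submartingale if $\Phi=W$, because $W$ is subadditive over disjoint unions. It takes values in $[0,1]$, so the increments $\Delta_v$ of its martingale part satisfy $\sum_v\hE_*[\Delta_v^2]\le1$.

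On $\cO_n$, the process falls by $\delta$ while $v\in[c_1n^2,c_2n^2]$, and therefore so does its martingale part. Kolmogorov's inequality gives
\[
\hP_*(\cO_n)\le\frac4{\delta^2}\sum_{c_1n^2\le v\le c_2n^2}\hE_*[\Delta_v^2].
\]
These intervals have bounded overlap, and the claim follows.
\qed

\subsection{Proof of Proposition~\ref{prop:typical}}\label{sec:gluing}
Let $\Lambda_0,\eta,t$ be as in Lemma~\ref{lem:reference}. Let $\Theta$ be a large integer, to be chosen below, and put
\[
m=\Theta n,\qquad v_0=m^2/(2\Lambda_0),\qquad\rho_0=\Lambda_0^2m .
\]
Let $O$ be a set with $|O|\le\Lambda n^2$. A connected graph $D$ disjoint from $O$ is \emph{admissible} for $O$ if the following hold.
\begin{enumerate}
\item[(A1)] $v_0\le|D|\le\Lambda_0m^2$.
\item[(A2)] There is $T\subset D$, of diameter at most $2\rho_0$ in $D$, such that $|O|+|D\setminus T|<v_0$ and $\sum_{u\in T}b_{O\cup D}(u)\ge\eta v_0$. We fix one such $T$.
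\item[(A3)] The quantity $W(O\cup D)$ (if $\Phi=W$) or $N_P(D)$ (if $\Phi=N_P$) is at least $(\theta-2\delta)(|O|+|D|)$.
\end{enumerate}
For $z\in O$, define the rate at which admissible clusters attach at $z$ by
\[
q_O(z)=\beta_c\sum_wJ(w-z)\,\pr\big(K^O(w)\text{ is admissible for }O\big).
\]
By (A1) and Lemma~\ref{lem:apriori}(a), $q_O\le C_2/m$ with $C_2=C_2(\Lambda_0)$.

\begin{lem}\label{lem:gluing}
If $\Theta$ is large enough, then for all large $n$, all $O$ with $|O|\le\Lambda n^2$, and all $y\in O$,
\[
\sum_{z\in O}\tau(y-z)\,q_O(z)\ge\frac t{2m}.
\]
\end{lem}

\pf{Proof}
Here $O$ is deterministic. Let $Z$ be the critical cluster of $y$, equipped with a breadth-first search tree rooted at $y$. Put $\ell=\lceil\sqrt{nm}\rceil$. Considering only vertices of depth at most $\rho_0$, let
\begin{itemize}
\item $N_1$ be the number of vertices having an ancestor (possibly themselves) that lies in $O$ and has depth at least $\ell$;
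\item $N_2$ be the number of ordered pairs whose last common ancestor has depth less than $\ell$;
\item $N_3$ be the sum of $J*\tau*\ind_O$ over the vertices of depth at least $\ell$.
\end{itemize}
The descendants of a vertex are joined to it by edges that are unexamined when it is discovered. Lemma~\ref{lem:apriori}(b),(d) and the BK inequality therefore give $\E N_1\lesssim|O|\rho_0/\ell^2$ and $\E N_2\lesssim\ell\rho_0^2$.

Let $p(u)$ be the probability that $u$ has depth in $[\ell,\rho_0]$. Then $p\lesssim\ell^{-2}$ and $\sum_up(u)\lesssim\rho_0$. By Lemma~\ref{lem:apriori}(e),
\[
\|p*\tau\|_\infty\lesssim\ell^{-2}(\rho_0\ell^2)^{1/3}\le\rho_0/\ell^2 ,
\]
so $\E N_3\lesssim|O|\rho_0/\ell^2$.

Fix a small $\gamma>0$, depending on $\delta,\eta,\Lambda_0$, and $P$. By Markov's inequality,
\[
\pr\big(N_1+N_3>\gamma m^2/\Lambda_0\big)+\pr\big(N_2>\gamma m^4/\Lambda_0^2\big)\le C(\gamma,\Lambda,\Lambda_0)\,\Theta^{-1/2}/m .
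\]
Choose $\Theta$ so that this is at most $t/(2m)$ and $\Lambda n^2\le\gamma m^2/\Lambda_0$. Then, with probability at least $t/(2m)$, the cluster $Z$ has the properties in Lemma~\ref{lem:reference} and
\[
N_1+N_3\le\gamma|Z|,\qquad N_2\le\gamma|Z|^2,\qquad|O|\le\gamma|Z| .
\]

Work on this event. All vertices of $Z$ have depth at most $\rho_0$. The squared sizes of the subtrees rooted at depth $\ell$ sum to $|Z|^2-N_2$, so one of these subtrees has at least $(1-\gamma)|Z|$ vertices. Remove from it the vertices counted by $N_1$, and call the result $T$. Then $T$ is a subtree that avoids $O$, it has diameter at most $2\rho_0$, and $|T|\ge(1-2\gamma)|Z|$.

Let $D$ be the cluster off $O$ that contains $T$, so that $T\subset D\subset Z$. By monotonicity and \eqref{eq:block},
\[
\sum_{u\in T}b_{O\cup D}(u)\ge\sum_{u\in T}b_Z(u)-N_3\ge W(Z)-3\gamma|Z| .
\]
An occurrence of $P$ in $Z$ whose vertices lie in $T$ is also an occurrence in $D$, so
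\[
N_P(D)\ge N_P(Z)-2\gamma|P||Z| .
\]
For small $\gamma$ these bounds show that $D$ is admissible. Thus, with probability at least $t/(2m)$, the vertex $y$ is connected to an admissible cluster off $O$.

Now condition on a given graph $D$ being a cluster off $O$. A path from $y$ first enters $D$ through an edge $\{z,w\}$ with $z\in O$ and $w\in D$, and until then it uses no edge touching $D$. This edge and the earlier part of the path are independent of each other and of the conditioning. Hence the conditional probability that $y$ is connected to $D$ is at most
\[
\sum_{z\in O}\sum_{w\in D}\tau(y-z)\,\beta_cJ(w-z).
\]
Summing over admissible $D$ proves the lemma.
\qed

\pf{Proof of Proposition~\ref{prop:typical}}
Let $n$ be a large scale in the set described in the proposition. Let $\cE_n$ be the set of $O\in\cK_n(\Lambda)$ such that $\Phi(O)\le(\theta-4\delta)|O|$ and
\[
\sum_{z\in O}U_O(z)\ind\{U_O(z)>\lambda_n\}\le\frac{t}{4C_2}|O| .
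\]
By Lemma~\ref{lem:potential}, $\pr(K\in\cE_n)\ge\delta/n$. For $O\in\cE_n$, summing Lemma~\ref{lem:gluing} over $y\in O$ gives
\[
\frac{t|O|}{2m}\le\sum_{z\in O}U_O(z)q_O(z)\le\lambda_n\sum_{z\in O}q_O(z)+\frac{t|O|}{4m}.
\]
Therefore
\begin{equation}\label{eq:capacity}
\sum_{z\in O}q_O(z)\ge\frac{t|O|}{4m\lambda_n}.
\end{equation}

Under $\hP_*$, let $N$ be the number of pairs $(e,e')$ of separating edges, with $e$ before $e'$, such that
\begin{itemize}
\item $O=D(e)$ belongs to $\cE_n$;
\item the part $D$ of the cluster between $e$ and $e'$ is admissible for $O$;
\item the endpoint of $e'$ in $D$ lies in $T$.
\end{itemize}
In the rest of this proof, $c$ and $C$ may depend on everything except $n$ and $\beta_*$. Apply Mecke's formula to $e$ and $e'$, and reveal first $O$ and then $D$. By Fatou's lemma, (A2), and \eqref{eq:capacity},
\[
\liminf\hE_*N\ge\beta_c\eta v_0\,\E\Big[\sum_{z\in K}q_K(z);\ K\in\cE_n\Big]\ge\frac{cn^2}{\lambda_n}.
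\]

We claim that $N\le Cn^2$. All separating edges lie on a geodesic from $0$ to $X$. The possible edges $e$ are within distance $\Lambda^2n$ of $0$, so there are at most $Cn$ of them. Let $e''$ be the last edge that occurs as $e'$ in some pair. By (A2), fewer than $v_0$ vertices of $D(e'')$ are at distance more than $2\rho_0$ from $e''$. Any other $e'$ has $D(e')\subset D(e'')$ and $|D(e')|\ge v_0$, so it lies within distance $2\rho_0$ of $e''$. There are thus at most $Cn$ choices of $e'$, which proves the claim.

Finally, suppose $N\ge1$. Attaching an edge at one vertex alters the count of $P$ by at most $|P|$. So for large $n$, (A3) and the definition of $\cE_n$ show that $\cO_n$ occurs, with $c_1=1/\Lambda$ and $c_2=\Lambda+\Lambda_0\Theta^2$. Hence
\[
\liminf\hP_*(\cO_n)\ge c/\lambda_n .
\]
By Lemma~\ref{lem:osc}, the sum of $1/\lambda_n$ over these scales is finite.
\qed

\subsection{Asymptotic independence of local and global statistics}\label{sec:indep}
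To have all spatial moments available, we remove very long edges. Assume \eqref{eq:tail}, fix $a>1/s$, and put $R=\eps^{-a}$. Let $\varphi$ be smooth and non-increasing, with $\varphi=1$ on $[0,1]$ and $\varphi=0$ on $[2,\infty)$. The \emph{truncated model} keeps each edge $\{u,v\}$ of $\omega_\beta$ independently with probability $\varphi(|u-v|/R)$. Its edge intensities are
\[
\kappa_\beta(v)=\beta J(v)\varphi(|v|/R).
\]
Write $\tilde\tau_\beta$ and $\tilde\chi$ for its two-point function and susceptibility. By the BK inequality,
\[
0\le\chi-\tilde\chi\lesssim R^{-s}\chi^2=o(\chi)\qquad\text{as }\beta\uparrow\beta_c .
\]
The tightness of patterns in Section~\ref{sec:escape} holds for this model too, by the same proof.

\begin{prop}\label{prop:indep}
Let $(G,X)$ be the cluster and the marked vertex under the size-biased law of either the original or the truncated model. For every $r$-pattern $P$, every bounded Lipschitz $g:\mathbb R^d\to\mathbb R$, and all $L_\beta\to\infty$,
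\[
\hE_\beta\Big[\big(\ind\{B_G(0,r)=P\}-\nu_P\big)\,g(X/L_\beta)\Big]\to0\qquad\text{as }\beta\uparrow\beta_c .
\]
\end{prop}

\pf{Proof}
We may assume $0\le g\le1$. Since $\sum_P\nu_P=1$, it suffices to show that the lower limit is nonnegative for every $P$.

Fix $\delta>0$. By Proposition~\ref{prop:typical} and Lemma~\ref{lem:regular}, there are arbitrarily large scales $n$ such that $\beta_1=\beta_c-1/n$ satisfies
\begin{equation}\label{eq:goodscale}
n^{-1}\,\E\big[|K_{\beta_1}|;\ N_P(K_{\beta_1})<(\nu_P-\delta)|K_{\beta_1}|\big]\le\delta .
\end{equation}
Fix such an $n$, and let $S$ be the cluster of $0$ formed by the edges of $G$ with label at most $\beta_1$. By tightness of patterns, we can take $n$ so large that $B_S(0,r)=B_G(0,r)$ with $\hP_\beta$-probability at least $1-\delta$ for all $\beta>\beta_1$.

As in the proof of \eqref{eq:dom}, the size-biased law of $S$ has density at most $C|S|/n$ with respect to its unbiased law. Without size-biasing, $S\subset K_{\beta_1}$, and $\pr(S=K_{\beta_1})\to1$ as $\beta\uparrow\beta_c$. Hence the Euclidean diameter of $S$ is tight under $\hP_\beta$, and \eqref{eq:goodscale} gives
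\[
\limsup_{\beta\uparrow\beta_c}\hP_\beta\big(N_P(S)<(\nu_P-\delta)|S|\big)\lesssim\delta .
\]
Up to an error tending to zero in mean, we can replace $g(X/L_\beta)$ by $|S|^{-1}\sum_{u\in S}g((X-u)/L_\beta)$, which is a function of $S$ viewed from $X$. By re-rooting, we can then replace $\ind\{B_S(0,r)=P\}$ by $N_P(S)/|S|$. The lower limit is therefore at least $-C\delta$.
\qed

\subsection{Asymptotics for the susceptibility}\label{sec:susc}

\begin{prop}\label{prop:susc}
For each $\delta>0$ there is a thin set of scales such that $\fa\,\eps\chi(\beta)\le1+\delta$ whenever $n\le1/\eps\le2n$ and $n$ is a scale outside this set.
\end{prop}

\pf{Proof}
Under $\hP_*$, at most one separating edge has label above $\beta$ and an endpoint in $K_\beta$. We compute the expected number of such edges by Mecke's formula and let $\beta_*\uparrow\beta_c$. Since $K_*=K$ eventually, Fatou's lemma gives
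\begin{equation}\label{eq:onebridge}
\eps\,\E\sum_{u\in K_\beta}b_K(u)\le1 .
\end{equation}

Fix a large $\Lambda$ and then a small $\gamma>0$. Choose $r$ with $\fa_r\le\fa+\gamma$, and a finite family $\cP$ of $r$-patterns with $\sum_{P\in\cP}\nu_P\ge1-\gamma$. Write $b^r(u)=b_{B_K(u,r)}(u)$, so that $b^r(u)\ge b_K(u)$. Call $K\in\cK_n(\Lambda)$ \emph{typical} if
\[
W(K)\ge(\fa-\gamma)|K|\qquad\text{and}\qquad N_P(K)\ge(\nu_P-\gamma/|\cP|)|K|\ \text{ for all }P\in\cP .
\]
For a typical cluster,
\[
\sum_{u\in K}b^r(u)\le|K|-\sum_{P\in\cP}N_P(K)(1-b_P(0))\le(\fa_r+2\gamma)|K| ,
\]
and hence $\sum_{u\in K}(b^r(u)-b_K(u))\le4\gamma|K|$.

By Proposition~\ref{prop:typical}, outside a thin set of scales, the probability that $K$ lies in $\cK_n(\Lambda)$ but is not typical is at most $\gamma/n$. For such $n$, Lemmas~\ref{lem:apriori}(a) and~\ref{lem:regular}(a) give
\begin{equation}\label{eq:late}
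\E\sum_{u\in K_\beta}\big(b^r(u)-b_K(u)\big)\lesssim\big(\Lambda^{-1/4}+\gamma\Lambda^{3/2}\big)n .
\end{equation}

By translation invariance, $\E\sum_{u\in K_\beta}b^r(u)=\E[|K_\beta|\,b^r(0)]$. Given $K_\beta$ with $B_{K_\beta}(0,r)=P$, we have $B_K(0,r)=P$ with probability at least $1-\eps|P|$. Proposition~\ref{prop:indep} with $g=1$ therefore gives
\[
\E\sum_{u\in K_\beta}b^r(u)\ge(\fa_r-o(1))\,\chi(\beta).
\]
Combining this with \eqref{eq:onebridge}, \eqref{eq:late}, and \eqref{eq:MF}, we obtain
\[
\fa\,\eps\chi(\beta)\le1+C(\Lambda^{-1/4}+\gamma\Lambda^{3/2})+o(1).
\]
Since finite sets are thin, this proves the claim.
\qed

\subsection{Proofs of Theorems~\ref{thm:spread} and~\ref{thm:main}}\label{sec:flow}
We work in the truncated model, with $\beta$ so close to $\beta_c$ that $1/2\le\eps\tilde\chi\le C_0$. Let $M_q=\sum_x|x|^q\tilde\tau_\beta(x)$. Fix $p\ge\max\{4,8C_0\}$ and $\gamma\in(0,1)$, and define
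\[
m_2=\eps M_2,\qquad m_p=(\eps M_p+R^p)^{2/p},\qquad\Psi=m_2+\gamma m_p+R^2 .
\]
We will bound the growth of $\Psi$. The term $m_p$ is included to provide uniform integrability. Write $\cD=\eps\,\partial_\beta$ for the derivative with respect to $\log(1/\eps)$.

The truncated model has finite range, and its cluster size has an exponential tail \cite{an}. So $M_q$ is differentiable, and Russo's formula applies. Let $(G,X)$ and $(G',X')$ be independent size-biased samples. Let $E_v$ be the event that $v$ is joined to $v+X'$ by a path in $v+G'$ that avoids $G$. Conditioning on the cluster on one side of a closed pivotal edge, we obtain
\begin{equation}\label{eq:russo}
\partial_\beta M_q=\tilde\chi^2\sum_v\partial_\beta\kappa_\beta(v)\,\hE\big[|X'+v-X|^q;\ E_v\big].
\end{equation}
The kernel $\partial_\beta\kappa_\beta$ is nonnegative and supported on $|v|\le2R$. It is at most $J$ plus a kernel of total mass $O(R^{-s}/\eps)=o(1)$, where the constant may depend on $a$ and $\varphi$. In particular, we may assume that its total mass is at most $2$.

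\begin{lem}\label{lem:flow}
There is $C_p$, independent of $\gamma$ and $\beta$, such that
\begin{equation}\label{eq:crude}
\cD m_2\le C_p\Psi\qquad\text{and}\qquad\gamma\,\cD m_p\le\gamma m_p+C_p\sqrt\gamma\,\Psi .
\end{equation}
Further, for fixed $\gamma$, as $\beta\uparrow\beta_c$,
\begin{equation}\label{eq:sharp}
\cD m_2\le\big(2\fa\,\eps\chi(\beta)-1\big)m_2+o(\Psi).
\end{equation}
\end{lem}

\pf{Proof}
For \eqref{eq:crude}, drop the event $E_v$ from \eqref{eq:russo}. The first bound is then immediate. For the second, we use the inequality
\[
(x+y+z)^p\le x^p+y^p+C_p\big(x^{p-1}(y+z)+y^{p-1}(x+z)+z^p\big),\qquad x,y,z\ge0 .
\]
It gives
\[
\eps^2\partial_\beta M_p\le4C_0\,\eps M_p+C_p\,m_p^{(p-1)/2}(\sqrt{m_2}+R).
\]
Since $R^2\le m_p$ and $p\ge8C_0$, it follows that
\[
\cD m_p\le m_p+C_p\sqrt{m_p}\,(\sqrt{m_2}+R).
\]
This proves \eqref{eq:crude}.

We turn to \eqref{eq:sharp}. For an $r$-pattern $P$ and an $r'$-pattern $P'$, let $F_v(P,P')$ be the indicator that $v+P'$ contains a path that avoids $P$ and joins $v$ to a vertex at distance $r'$ from $v$. We first claim that
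\begin{equation}\label{eq:localescape}
\sum_{P'}\nu_{P'}F_v(P,P')\le H(P,v)+C|P|/r' .
\end{equation}
To see this, root $\hP_*$ at $v$, and suppose that $F_v=1$ but the marked vertex is not in $K^P_{\beta_*}(v)$. Then $K^P_{\beta_*}(v)$ reaches distance $r'$ from $v$, which has unbiased probability $O(1/r')$ by Lemma~\ref{lem:apriori}(c). Given this cluster, the marked vertex must be joined to a vertex of $P$ by a path that avoids it. The expected number of such vertices is at most $|P|\chi(\beta_*)$. This proves \eqref{eq:localescape}.

Let $\bar F_v=\sum_{P,P'}\nu_P\nu_{P'}F_v(P,P')$. By \eqref{eq:localescape} and dominated convergence, we can choose $r$ and then $r'$ so that $\sum_vJ(v)\bar F_v$ is at most $\fa$ plus an arbitrarily small amount.

Since $\hE|X|^p\lesssim(\Psi/\gamma)^{p/2}$, the variables $|X'+v-X|^2/\Psi$ with $|v|\le2R$ are uniformly integrable. For fixed $v$, the event $E_v$ implies that $F_v(B_G(0,r),B_{G'}(0,r'))=1$, unless $X'$ is within distance $r'$ of $0$. The latter has probability $o(1)$.

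Apply Proposition~\ref{prop:indep} with $L_\beta=\sqrt\Psi\to\infty$. In every subsequential limit, the two patterns have the laws given by $\nu$ and are independent of $(X,X')/\sqrt\Psi$. Since $\hE X=0$, for each fixed $v$,
\[
\hE\big[|X'+v-X|^2;\ E_v\big]\le\bar F_v\,\hE|X'-X|^2+o(\Psi)=2\bar F_v\,M_2/\tilde\chi+o(\Psi).
\]
The left side is $O(\Psi)$ uniformly in $|v|\le2R$, so we may sum over $v$ in \eqref{eq:russo}. This yields
\[
\eps^2\partial_\beta M_2\le2\fa\,\eps\tilde\chi\,m_2+o(\Psi).
\]
Since $\cD m_2=\eps^2\partial_\beta M_2-m_2$ and $\tilde\chi\le\chi$, we obtain \eqref{eq:sharp}.
\qed

\pf{Proof of Theorem~\ref{thm:spread}}
Fix $\zeta>0$, and choose $\gamma$ with $C_p\sqrt\gamma\le\zeta/2$. Note that $\cD R^2=2aR^2$ and $2a>1$. Apply Proposition~\ref{prop:susc} with $\delta$ such that $1+2\delta\le2a$. Together with Lemma~\ref{lem:flow}, it shows that
\[
\cD\log\Psi\le2a+\zeta
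\]
whenever $n\le1/\eps\le2n$ and $n$ lies outside a thin set of scales. On the remaining scales, \eqref{eq:crude} shows that $\cD\log\Psi$ is bounded above by a constant. The exponents of a thin set have lower density zero, so
\[
\liminf_{\beta\uparrow\beta_c}\frac{\log\Psi}{\log(1/\eps)}\le2a+\zeta .
\]
Since $M_2/\tilde\chi\le2\Psi$, Chebyshev's inequality gives
\[
\sum_{|x|\le2\sqrt\Psi}\tau(x)\ge\sum_{|x|\le2\sqrt\Psi}\tilde\tau_\beta(x)\ge\frac{\tilde\chi}2\ge\frac1{4\eps}.
\]
The upper limit in the theorem is therefore at least $2/(2a+\zeta)$. Now let $\zeta\downarrow0$ and $a\downarrow1/s$.
\qed

\pf{Proof of Theorem~\ref{thm:main}}
Suppose (a) fails, so that \eqref{eq:MF} holds. By Lemma~\ref{lem:apriori}(e), $\sum_{|x|\le R}\tau(x)\lesssim R^{d/3}$. This contradicts Theorem~\ref{thm:spread}, because $s>d/3$.

If (b) fails, then $\pr(|K|\ge m)\le Cm^{-1/2}$ for all $m$, which implies \eqref{eq:MF} by \cite[Theorem~1.1]{hut-ineq}. If (c) fails, then the triangle condition holds, which implies \eqref{eq:MF} by \cite{an,hut-tri}. Thus (b) and (c) follow from (a).
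\qed

\section{Proofs: discrete torus}\label{sec:torus}

\pf{Proof of Theorem~\ref{thm:torus}}
Let $\chi$ and $\beta_c\in(0,\infty]$ refer to the model on $\bZ^d$ with the same kernel. The kernel on the torus is at most the periodization of the kernel on $\bZ^d$. The covering argument of \cite{bs} (see also \cite[Proposition~2.1]{hh}) therefore gives $\chi_n(\beta)\le\chi(\beta)$. Conversely, every fixed box embeds in $\bT_n^d$ with the same kernel when $n$ is large, so $\liminf_n\chi_n(\beta)\ge\chi(\beta)$.

Suppose \eqref{eq:ER} holds. Taking $\beta=0$ shows that $c\le\beta_n\le C$, so $\beta_n\to\beta_\infty$ along a subsequence. For $\beta>\beta_\infty$, the lower bound in \eqref{eq:ER} gives $\chi(\beta)\ge cn^{d/3}$ for all large $n$ in the subsequence. Hence $\chi(\beta)=\infty$, and $\beta_c\le\beta_\infty$. For $\beta<\beta_\infty$, the upper bound gives $\chi(\beta)\le C/(\beta_\infty-\beta)$. Hence $\beta_c=\beta_\infty<\infty$, and \eqref{eq:MF} holds. This contradicts Theorem~\ref{thm:main}(a).
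\qed

\end{document}
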